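\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{A Halmos--von Neumann theorem for three-interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma(T)$ be the group generated by the translations of a three-interval exchange $T$. For almost every $T$, and for every $T$ with Keane's condition and a finite Lagrange constant, we prove that any minimal three-interval exchange $S$ is conjugate to $T$ if $\Gamma(S)=\Gamma(T)$, and is spectrally disjoint from $T$ otherwise. For these systems, spectral isomorphism, measure-theoretic isomorphism and topological conjugacy of the natural codings are therefore the same relation. In particular, the constant defining Ferenczi's generalized Lagrange spectrum of three-interval exchanges is a spectral invariant.
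\end{abstract}

Ferenczi \cite{fer} generalized the Lagrange spectrum by means of the number $\B=\limsup\frac1{ne_n}$, where, following Boshernitzan \cite{bos}, $e_n$ is the least frequency of a word of length $n$. This number is an invariant of topological conjugacy. For a rotation it is the Lagrange constant of the angle, and then much more is true: the group of eigenvalues is a complete invariant of isomorphism \cite{hvn} and gives the angle up to sign, so that $\B$ can be read from the Koopman operator. The next family studied in \cite{fer} consists of the three-interval exchanges. Almost all of them are weakly mixing \cite{ks}, and eigenvalues are of no help in telling them apart.

Several partial answers to their isomorphism problem are known. Berth\'e, Chekhova and Ferenczi \cite{bcf} distinguished certain pairs. Del Junco \cite{dj}, then Ferenczi, Holton and Zamboni \cite{fhz4}, obtained minimal self-joinings for badly approximable parameters. These form a null set, and a typical exchange has on the contrary a Poulsen simplex of self-joinings \cite{ce2}. Chaika \cite{cha} proved that a given ergodic transformation is spectrally disjoint from almost every interval exchange, with an exceptional null set that is not described. Disjointness of powers is studied in \cite{ce1}, and spectral disjointness from mixing systems in \cite{ber}.

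In this paper we solve both the isomorphism problem and the spectral isomorphism problem for the three-interval exchanges we call \emph{tight}: those for which $ne_n$ is small only on a set of small logarithmic density. They form a set of full measure, and include all those giving a finite point of Ferenczi's spectrum. The role of the group of eigenvalues is taken by the group $\Gamma(T)\subset\R$ generated by the translations of $T$. Theorem \ref{main} states that \emph{if $T$ is tight and $S$ is any minimal three-interval exchange, then either $\Gamma(S)=\Gamma(T)$ and the two are conjugate, or they have no spectral component in common apart from the constants}. So, within this family, Chaika's exceptional set is countable and explicit for almost every $T$. Moreover, exchanges giving different points of the generalized Lagrange spectrum are always spectrally disjoint.

As in \cite{ce1,ce2}, we attach to $T$ a torus with two marked points, which we renormalize. We compare $T$ and $S$ through the weak limits of their powers, a method going back to \cite{ks}. The main point of Section 3 is that the powers $T^{n}$ can have a nontrivial weak limit only if, at most scales, the vertical vector of length $n$ is close to the lattice of the torus. This combines a martingale argument with a shearing argument in the spirit of \cite{dj,rat}. Section 4 turns such approximate coincidences between two lattices into an exact linear relation. The proof is completed in Section 5, at the end of which we discuss what remains open.

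\section{Preliminaries}

\subsection{The transformations}

\begin{definition}
For $\alpha,\beta>0$ with $\alpha+\beta<1$, the \emph{three-interval exchange} $T$ on $I=[0,1[$ translates $[0,\alpha[$, $[\alpha,\alpha+\beta[$ and $[\alpha+\beta,1[$ respectively by $1-\alpha$, $1-2\alpha-\beta$ and $-\alpha-\beta$. Its \emph{group of translations} is
$$\Gamma(T)=\Z(1-\alpha)+\Z(\alpha+\beta).$$
\end{definition}

The map $T$ is the first return to $I$ of the rotation $Ru=u+1-\alpha$ of the circle $\T=\R/(1+\beta)\Z$. Throughout, an \emph{exchange} is a minimal three-interval exchange, that is, one for which $R$ is irrational. It is uniquely ergodic, for Lebesgue measure. It satisfies Keane's \emph{i.d.o.c.\ condition} if and only if $1\notin\Gamma(T)$. In that case the cylinders of length $n$ of its natural coding are the $2n+1$ intervals cut out by the points $T^{-i}\alpha$ and $T^{-i}(\alpha+\beta)$, $0\le i<n$.

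\begin{definition}
For an i.d.o.c.\ exchange, let $e_n$ be the least length of these intervals, and
$$\B=\limsup_{n\to\infty}\frac1{ne_n},\qquad \B'=\liminf_{n\to\infty}\frac1{ne_n}.$$
An exchange is \emph{tight} if it is i.d.o.c.\ and
$$\lim_{c\to0}\ \limsup_{N\to\infty}\ \frac1{\log N}\sum_{n\le N,\ ne_n<c}\frac1n=0 .$$
\end{definition}

The values of $\B$ and $\B'$ form the upper and lower BL spectra of \cite{fer}. Clearly $\B<\infty$ implies tightness, and tightness implies Boshernitzan's criterion $\B'<\infty$.

\begin{definition}
Let $U_Tf=f\circ T$ act on the space $L^2_0$ of square-integrable functions of mean zero on $I$. Two exchanges $T$ and $S$ are \emph{spectrally disjoint} if the maximal spectral types of $U_T$ and $U_S$ on $L^2_0$ are mutually singular.
\end{definition}

\subsection{Marked lattices}

The norm of a vector or a matrix is the largest modulus of its entries. We call $x$ the \emph{abscissa} and $y$ the \emph{height} of $(x,y)$. All lattices are in $\R^2$ and have covolume one. For $t\in\Z$ we put $g_t=\diag(2^t,2^{-t})$.

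\begin{definition}
A \emph{marked lattice} is a pair $M=(\Lambda,\Lambda+v)$, where $\Lambda$ is a lattice and $v\notin\Lambda$. Its \emph{marked points} are those of $\Lambda\cup(\Lambda+v)$, and $\ell(M)$ is the least distance between two of them. The \emph{charge} of a bounded set is the number of its points in $\Lambda$ minus the number of its points in $\Lambda+v$. We say that $\Lambda$, or $M$, is \emph{regular} if $\Lambda$ has no nonzero horizontal or vertical vector.
\end{definition}

The space $\X$ of marked lattices is an open subset of full Haar measure of $\mathrm{ASL}_2(\R)/\mathrm{ASL}_2(\Z)$. By Mahler's criterion the sets $\{\ell\ge c\}$, $c>0$, are compact.

\begin{definition}
For an exchange $T$, let $\Lambda_T$ be the lattice generated by $(\alpha-1,\frac1{1+\beta})$ and $(1+\beta,0)$, and let $M_T=(\Lambda_T,\Lambda_T+(1,0))$.
\end{definition}

The abscissa maps $\Lambda_T$ bijectively onto $\Gamma(T)$. If $(x,y)\in\Lambda_T$, then $m=(1+\beta)y$ is an integer and $R^mu=u-x$. For $y>0$, let
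$$V_y(u)=\sum_{i=1}^m1_I(R^iu),$$
which we also regard as a periodic function on $\R$. It counts the $(x',y')\in\Lambda_T$ with $0<y'\le y$ and $u-x'\in I$. Thus, for $(x,y)$ and $(\xi,\eta)$ in $\Lambda_T$ with positive heights,
\begin{gather}
T^{V_y(u)}u=u-x\quad\text{if $u$ and $u-x$ are in $I$},\label{ret}\\
V_y(u+s)-V_y(u)=\text{the charge of }\ ]u,u+s]\times\,]0,y]\quad(s>0),\label{cha}\\
V_\eta(u-x)-V_\eta(u)=V_y(u-\xi)-V_y(u).\label{com}
\end{gather}
The last identity comes from splitting the sum $V_{y+\eta}(u)$ in two ways. If $(x,y)$ is primitive, the points $Ru,\dots,R^mu$ are within $|x|$ of $m$ equally spaced points. This gives the Denjoy--Koksma inequality
\begin{equation}\label{dk}
\Big|\sum_{i=1}^mf(R^iu)-y\int_\T f\Big|\le(1+2|xy|)\Var f .
\end{equation}

For $u\in I$ and $n\ge1$, the \emph{$n$-th return vector} of $u$ is the $(x,y)\in\Lambda_T$ with $y>0$, $u-x\in I$ and $V_y(u)=n$. Let $D(n)$ be the supremum of $|y-n|$ over $u\in I$, and $D(0)=0$. By uniform distribution, $D(n)=o(n)$.

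The link between $e_n$ and $\ell$ used in the next lemma is classical, see for example \cite{hmu}.

\begin{lemma}\label{tig}
An exchange $T$ is tight if and only if the upper density of $\{t\in\N:\ell(g_tM_T)<c\}$ tends to $0$ with $c$. In that case $D(n)=O(n^\eps)$ for every $\eps>0$.
\end{lemma}

\begin{proof}
If $1\in\Gamma(T)$, two marked points lie on the same vertical and $\ell(g_tM_T)\to0$. So assume $T$ is i.d.o.c., and let $\delta(Y)$ be the least horizontal distance between two marked points whose heights differ by at most $Y$. The endpoints of the cylinders of length $n$ are abscissae of marked points in $[0,1]\times[0,2n]$, and every marked point in $[0,1]\times[0,n/2]$ gives an endpoint. Also, two marked points at horizontal distance less than $1/3$ and vertical distance $Y$ can be translated by $\Lambda_T$ into $[0,1]\times[0,Y+C]$, where $C$ depends only on $T$. Hence, for large $n$,
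$$\delta(2n)\le e_n\le\delta(n/3).$$
Let $2^t\le n<2^{t+1}$. If $\ell(g_tM_T)<c\le1/3$, we get $ne_n\le2c$. If $ne_n<4^{-L}$, we get $\ell(g_{t+L}M_T)\le2^{2-L}$. The equivalence follows.

As $\ell(g_tM_T)$ changes by a factor at most $2$ at each step, tightness forces $\ell(g_tM_T)=2^{-o(t)}$. Hence $|x|\ge y^{-1-o(1)}$ for $(x,y)\in\Lambda_T$, $y\to+\infty$. The angle of $R$ is therefore of Diophantine type one, and $V_y=y+O(y^\eps)$ uniformly by \cite[Chapter 2, Theorem 3.2]{kn}.
\end{proof}

\begin{proposition}\label{ae}
For Lebesgue almost every $(\alpha,\beta)$, the exchange $T$ is tight.
\end{proposition}

\begin{proof}
Haar measure is finite and $g_1$-invariant. By Birkhoff's theorem, for almost every $M\in\X$ the density of $\{t\in\N:\ell(g_tM)<c\}$ tends to $0$ with $c$. The map
$$(\alpha,\beta,a,b,\zeta)\longmapsto M=\begin{pmatrix}a&0\\ b&1/a\end{pmatrix}\big(\Lambda_T,\Lambda_T+(1,\zeta)\big),\qquad a>0,$$
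is a local diffeomorphism: one recovers $a$ from the abscissa of the marked vector, then $\alpha,\beta$ from the abscissae of the basis, then $b$, then $\zeta$. By Fubini's theorem, for almost every $(\alpha,\beta)$ one of these $M$ has the above property. Conjugation by $g_t$, $t\ge0$, keeps a lower triangular matrix bounded, so $\ell(g_tM)\le C(\ell(g_tM_T)+2^{-t})$. We conclude by Lemma \ref{tig}.
\end{proof}

\section{The classification}

\begin{theorem}\label{main}
Let $T$ be a tight exchange and $S$ any exchange.
\begin{itemize}
\item If $\Gamma(S)=\Gamma(T)$, then $S$ and $T$ are isomorphic by a piecewise isometry of $I$, and their two-sided natural codings are topologically conjugate.
\item If $\Gamma(S)\ne\Gamma(T)$, then $S$ and $T$ are spectrally disjoint.
\end{itemize}
This applies to almost every $T$, and to every i.d.o.c.\ exchange $T$ with $\B<\infty$.
\end{theorem}

The condition is explicit. Rescale $\T$ to length one, so that $T$ is induced by the rotation of angle $a=\frac{1-\alpha}{1+\beta}$ on an interval of length $b=\frac1{1+\beta}$. Then $\Gamma(T)=\frac1b(\Z+a\Z)$. If $a',b'$ are the parameters of $S$, the two groups are equal if and only if
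$$a'=\frac{pa+q}{ra+s},\qquad b'=\frac{b}{|ra+s|}\qquad\text{for some }\begin{pmatrix}p&q\\ r&s\end{pmatrix}\in\mathrm{GL}_2(\Z).$$

\begin{corollary}\label{cor}
A tight exchange $T$ is spectrally disjoint from all exchanges but countably many. For any exchange $S$, the product $T\times S$ is uniquely ergodic if and only if $\Gamma(S)\neq\Gamma(T)$.

Any two i.d.o.c.\ exchanges with different values of $\B$ are spectrally disjoint. The same holds for $\B'$ if one of the two is tight.
\end{corollary}

\begin{proof}
Spectrally disjoint systems have no joining other than the product \cite{hp}, whereas isomorphic ones have a graph joining. This gives the first part. If the values of $\B$ differ, one of them is finite, so one of the exchanges is tight. Finally, $\B$ and $\B'$ are preserved by a conjugacy of the codings, since each cylinder of length $n$ in one of them contains the image of a cylinder of length $n+O(1)$ in the other.
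\end{proof}

The first half of Theorem \ref{main} is elementary and does not use tightness. It amounts to changing the direction of projection of a cut-and-project set; see \cite{gmp} for this point of view on three-interval exchanges.

\begin{proof}[Proof of the first half of Theorem \ref{main}]
Let $\Gamma=\Gamma(S)=\Gamma(T)$. The orbit of $u$ is $(u+\Gamma)\cap I$ for both maps. The map $T$ visits the points $u-x$ in the order of the heights of the vectors $(x,y)\in\Lambda_T$, and likewise for $S$. Having the same abscissae and the same covolume, $\Lambda_T$ and $\Lambda_S$ correspond under a map $(x,y)\mapsto(x,y')$, where $y'=\pm y+bx$ for some real $b$.

Suppose the sign is $+$. Among the $(x,y)\in\Lambda_T$ with $u-x\in I$, let $\iota(u)$ be the number with $y<0<y'$ minus the number with $y'<0<y$. Only vectors with $|x|<1$ and $|y|\le|b|$ contribute, so $\iota$ is a step function with jumps in $\Gamma\cup(\Gamma+1)$. It is the excess of the $T$-past of $u$ over its $S$-past. Therefore, if $u'=T^iu=S^ju$, then $\iota(u')-\iota(u)=i-j$. It follows that $H(u)=S^{\iota(u)}u$ is a bijection of each orbit and satisfies $HT=SH$. It is an interval exchange.

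If the sign is $-$, the same argument conjugates $T^{-1}$ to $S$, and $u\mapsto1-u$ conjugates $T$ to $T^{-1}$, up to finitely many points.

In both cases the conjugacy preserves the algebra generated by the intervals with endpoints in $\Gamma\cup(\Gamma+1)$. For both maps, this is the algebra of clopen sets of the two-sided natural coding, so the codings are conjugate.
\end{proof}

\section{Weak limits of powers}

In this section $T$ is any exchange, $U=U_T$, and $t_k$ is a sequence of integers tending to $+\infty$. Functions on $I$ are extended by zero to $\T$.

Suppose that $g_{t_k}\Lambda_T$ converges to a lattice $\Lambda$, and that $\gamma\in\Lambda$ has positive height. Its \emph{approximants} are the vectors $(x_k,y_k)\in\Lambda_T$ with $g_{t_k}(x_k,y_k)\to\gamma$, and we write $\tau_k=V_{y_k}$. Then
\begin{equation}\label{tau}
\begin{gathered}
\tau_k-y_k\text{ is uniformly bounded},\qquad\tau_k\text{ has }O(2^{t_k})\text{ discontinuities},\\
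\tau_k\circ R=\tau_k\text{ outside a set of measure }O(2^{-t_k}).
\end{gathered}
\end{equation}
The first property follows from \eqref{dk}, on writing $\gamma$ as a multiple of a primitive vector. The second is clear, and the third follows from $\tau_k(Ru)-\tau_k(u)=1_I(Ru-x_k)-1_I(Ru)$.

\subsection{Times given by the lattice}

\begin{lemma}\label{ind}
Suppose $g_{t_k}\Lambda_T$ converges to a regular lattice. Let $A_k\subset\T$ satisfy $|A_k\triangle RA_k|=O(2^{-t_k})$ and $|A_k|/|\T|\to a$. Let $f_k$ be bounded in $L^2(\T)$, with $\Var f_k=o(2^{t_k})$. Then
$$\int_{A_k}f_k-a\int_\T f_k\to0 .$$
\end{lemma}

\begin{proof}
The limit lattice has a primitive vector with height in $]0,\eps[$. Let $(x_k,y_k)$ be its approximants and $m_k=(1+\beta)y_k$. For $1\le i\le m_k$ we have $|A_k\triangle R^iA_k|=O(\eps)$, hence $\int_{A_k}f_k\circ R^i=\int_{A_k}f_k+O(\sqrt\eps)$. By \eqref{dk}, the average of the $f_k\circ R^i$ over these $i$ differs from the mean of $f_k$ by a quantity tending uniformly to $0$. Let $k\to\infty$, then $\eps\to0$.
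\end{proof}

\begin{lemma}\label{fac}
Suppose $g_{t_k}\Lambda_T$ converges to a regular lattice $\Lambda$. Let $\gamma\in\Lambda$ have positive height, and put $h_k=\lfloor y_k\rfloor$. Along a subsequence, there is a Laurent polynomial $P$ with $P(1)=1$ such that, for all integers $r_k=o(2^{t_k})$,
$$U^{h_k+r_k}-P(U)U^{r_k}\to0\quad\text{weakly.}$$
\end{lemma}

\begin{proof}
Let $A_k^j=\{\tau_k=h_k-j\}\subset\T$. By \eqref{tau}, only $j$ in a fixed finite set occur. We may assume $|A_k^j|/|\T|\to a_j$, and we put $P(z)=\sum a_jz^j$. For $f,\varphi$ Lipschitz on $I$, \eqref{ret} gives
$$\int_I f(T^{h_k+r_k}u)\varphi(u)\,du=\sum_j\int_{A_k^j}(U^{r_k+j}f)(u-x_k)\,\varphi(u)\,du+o(1).$$
The variation of $U^{r_k+j}f$ is $O(|r_k|+1)=o(2^{t_k})$, while $x_k=O(2^{-t_k})$. So we may delete $x_k$ and apply Lemma \ref{ind}. The right side becomes $\sum_ja_j\int_I(U^{r_k+j}f)\varphi+o(1)$.
\end{proof}

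\subsection{Times far from the lattice}

For a lattice $\Lambda$, an integer $t$ and a real $w$, we put
$$d_\Lambda(t,w)=\dist\big(g_t(0,w),\,g_t\Lambda\big).$$
This is an even and subadditive function of $w$.

\begin{lemma}\label{box}
Suppose $g_{t_k}M_T$ converges to a regular $M=(\Lambda,\Lambda+v)\in\X$. Then $T$ is weakly mixing. Moreover, let $(\xi_k,\eta_k)\in\Lambda_T$ be such that $d_{\Lambda_T}(t_k,\eta_k)$ is bounded away from zero. Then, along a subsequence and for some $\gamma\in\Lambda$ of positive height, the measure of $\{u:\tau_k(u-\xi_k)\ne\tau_k(u)\}$ is bounded away from zero.
\end{lemma}

\begin{proof}
We begin with the second assertion. After subtracting vectors of $g_{t_k}\Lambda_T$, we may assume that $g_{t_k}(0,\eta_k)$ tends to some $\omega\notin\Lambda$. Choose $\delta>0$ such that $0$ is the only marked point of $M$ in $[-\delta,\delta]^2$, and $\omega+[-\delta,\delta]^2$ does not meet $\Lambda$. Choose $\gamma$ with height $Y\in\,]0,\delta/2[$, and put
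$$s_k=2^{-t_k}Y,\qquad O=\,]{-\tfrac23}Y,-\tfrac13Y[^{\,2},\qquad B_k=\{u\in I:(2^{t_k}u,0)\in O+g_{t_k}\Lambda_T\}.$$
The horizontal flow on $\R^2/\Lambda$ is minimal. By compactness, there is $L$ such that, for all lattices $\Lambda^*$ near $\Lambda$, every horizontal segment of length $L$ meets $O+\Lambda^*$ in a set of length at least $1/L$. Hence $|B_k|$ is bounded away from zero.

For $u\in B_k$ and large $k$, the box $]u,u+s_k]\times\,]0,y_k]$ has charge $1$. Its translate by $(0,\eta_k)$, or equivalently by $(-\xi_k,0)$, has charge at most $0$. By \eqref{cha},
\begin{equation}\label{one}
\tau_k(u+s_k)-\tau_k(u)=1,\qquad\tau_k(u+s_k-\xi_k)-\tau_k(u-\xi_k)\le0 .
\end{equation}
So $\tau_k(\cdot-\xi_k)-\tau_k$ is nonzero at $u$ or at $u+s_k$, as required.

Suitable $(\xi_k,\eta_k)$ always exist: take $\eta_k\sim2^{t_k}$. If $Uf=zf$ with $|f|=1$, then \eqref{ret} and the continuity of translations in $L^2$ show that $z^{\tau_k}\to1$ in measure on $I$. The first relation in \eqref{one} now gives $z=1$.
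\end{proof}

Let $E_t$ be the conditional expectation with respect to the partition of $I$ into dyadic intervals of length $2^{-t}$.

\begin{proposition}\label{key}
Suppose $g_{t_k}M_T$ converges to a regular element of $\X$. Let $n_k$ be positive integers such that $D(n_k)=o(2^{t_k})$ and $d_{\Lambda_T}(t_k,n_k)$ is bounded away from zero. Let $f\in L_0^2$ and $F_k^j=U^{n_k+j}f$. Assume that
\begin{equation}\label{inc}
\|E_{t_k+L}F_k^j-E_{t_k-L}F_k^j\|_2\to0\qquad\text{for all }j\in\Z,\ L\ge1.
\end{equation}
Then $U^{n_k}f\to0$ weakly.
\end{proposition}

\begin{proof}
We may assume that $U^{n_k}f$ has a weak limit $F$. Choose $(\xi_k,\eta_k)\in\Lambda_T$ with $|\eta_k-n_k|\le1$, take $\gamma$ from Lemma \ref{box}, and put $c_k(u)=\tau_k(u-\xi_k)-\tau_k(u)$. These functions are integer-valued and uniformly bounded. So, along a subsequence, there is an integer $c\ne0$ such that $A_k=\{c_k=c\}$ satisfies $|A_k|/|\T|\to a>0$. By \eqref{tau}, $A_k$ is a union of $O(2^{t_k})$ intervals, and $|A_k\triangle RA_k|=O(2^{-t_k})$.

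Let $(\xi,\eta)$ be the $n_k$-th return vector of $u\in I$. By \eqref{com},
$$V_\eta(u-x_k)=n_k+\tau_k(u-\xi)-\tau_k(u).$$
Here $u-\xi=R^i(u-\xi_k)$ with $|i|\le2D(n_k)+2=o(2^{t_k})$. By \eqref{tau}, the set where $\tau_k\circ R^i\neq\tau_k$ for at least one $i$ in this range has measure $o(1)$. Thus, by \eqref{ret}, for $u\in I$ outside a set of measure $o(1)$,
$$T^{n_k+c_k(u)}(u-x_k)=T^{n_k}u-x_k .$$
Let $\varphi$ be Lipschitz on $I$. As $T$ preserves the measure and translations are continuous in $L^2$, we obtain
\begin{equation}\label{two}
\int_{A_k-x_k}F_k^c\,\varphi-\int_{A_k}F_k^0\,\varphi\to0 .
\end{equation}

Choose $L_k\to\infty$ so slowly that $t_k-L_k\to\infty$ and that \eqref{inc} holds with $L=L_k$ for $j\in\{0,c\}$. Let $A$ be either $A_k$ or $A_k-x_k$. The function $1_A\varphi$ is bounded and has variation $O(2^{t_k})$, so it differs from $E_{t_k+L_k}(1_A\varphi)$ by $o(1)$ in $L^2$. The function $(E_{t_k-L_k}F_k^j)\varphi$ has variation $O(2^{t_k-L_k})$, so Lemma \ref{ind} applies to it. Hence, with errors $o(1)$,
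$$\int_AF_k^j\varphi\approx\int_A(E_{t_k+L_k}F_k^j)\varphi\approx\int_A(E_{t_k-L_k}F_k^j)\varphi\approx a\int_I(E_{t_k-L_k}F_k^j)\varphi\approx a\int_IF_k^j\varphi .$$
With \eqref{two}, this gives $U^cF=F$. As $T$ is weakly mixing and $F$ has mean zero, $F=0$.
\end{proof}

There are two situations in which \eqref{inc} can be ensured.

\begin{corollary}\label{qui}
Let $f\in L^2_0$ be nonzero, and suppose $g_{t_k}M_T\to M=(\Lambda,\Lambda+v)\in\X$.
\begin{enumerate}
\item[(a)] Suppose $n_k\sim w2^{t_k}$ with $w>0$, and $U^{n_k}f$ does not tend weakly to $0$. Then $d_\Lambda(-i_m,w)\to0$ for every sequence $i_m\to+\infty$ such that $g_{-i_m}M$ converges to a regular element of $\X$.
\item[(b)] Suppose $M$ is regular, the integers $n_k$ satisfy $D(|n_k|)=o(2^{t_k})$, and $U^{n_k}f$ converges in norm. Then $d_{\Lambda_T}(t_k,n_k)\to0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) If not, we may assume that $d_\Lambda(-i_m,w)$ is bounded away from zero. Pass to a subsequence of $k$ along which $U^{n_k}f$ has a nonzero weak limit and all the limits
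$$b_j(i)=\lim_k\|E_{t_k-i}U^{n_k+j}f\|_2^2,\qquad i,j\in\Z,$$
exist. They are nonnegative and nonincreasing in $i$. So, for fixed $j$ and $L$,
$$\lim_k\|(E_{t_k-i+L}-E_{t_k-i-L})U^{n_k+j}f\|_2^2=b_j(i-L)-b_j(i+L)\longrightarrow0\quad(i\to+\infty).$$
For fixed $i$, we also have $D(n_k)=o(2^{t_k-i})$ and $d_{\Lambda_T}(t_k-i,n_k)\to d_\Lambda(-i,w)$. Hence, if $k(m)$ grows fast enough, the sequences $t_{k(m)}-i_m$ and $n_{k(m)}$ satisfy the hypotheses of Proposition \ref{key}. This is a contradiction.

(b) If not, pass to a subsequence along which the distance is bounded away from zero and $n_k$ has constant sign. By the spectral theorem $U^{-n_k}f$ also converges in norm, so we may assume $n_k>0$. Norm convergence implies \eqref{inc}. Then Proposition \ref{key} says that the limit is $0$, whereas it has the same norm as $f$.
\end{proof}

\subsection{Degenerate scales}

\begin{lemma}\label{deg}
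Suppose $\ell(g_{t_k}M_T)\to0$. Along a subsequence, one of the following holds.
\begin{enumerate}
\item[(i)] For every $w>0$ and every nonzero $f$ with continuous spectral measure, there are integers $n_k\sim w2^{t_k}$ such that $\langle U^{n_k}f,f\rangle$ does not tend to $0$.
\item[(ii)] For some $w>0$, there are integers $n_k\sim w2^{t_k}$ such that $U^{n_k}$ tends strongly to the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the shortest nonzero vector of $g_{t_k}\Lambda_T$ tends to $0$ along a subsequence. We get primitive $(x_k,y_k)\in\Lambda_T$ with $x_k=o(2^{-t_k})$ and $0<y_k=o(2^{t_k})$. As $R$ is irrational, $y_k\to\infty$. Put $\tau_k=V_{y_k}$. By \eqref{dk}, $\tau_k-y_k$ is bounded. So we can choose integers $h_k=y_k+O(1)$ such that, with $A_k^i=\{u\in I:\tau_k(u)=h_k+i\}$, we have $|A_k^0|\to a>0$ along a subsequence. The sets $A_k^0$ are asymptotically $T$-invariant, so by ergodicity their indicators tend weakly to $a$.

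Let $j_k=\lfloor w2^{t_k}/h_k\rfloor$, which tends to infinity. The function $\tau_k$ has $O(y_k)$ discontinuities, and $y_kj_k|x_k|\to0$. So, for $u\in I$ outside a set of measure $o(1)$, the segment from $u$ to $u-j_kx_k$ lies in $I$ and $\tau_k$ is constant on it. For these $u$, \eqref{ret} gives $T^{j\tau_k(u)}u=u-jx_k$ for $0\le j\le j_k$. Consequently, in $L^2$ and for each fixed $l\geq 0$,
$$U^{lh_k}f=\sum_i1_{A_k^i}U^{-li}f+o(1),\qquad U^{j_kh_k}(1_{A_k^0}f)=1_{A_k^0}f+o(1).$$
(The second relation holds on $A_k^0$, hence on $I$ because the two functions have the same norm.) For $i\ne0$, the averages $\frac1L\sum_{l<L}U^{-li}f$ tend to $0$, as the spectral measure of $f$ is continuous. Therefore
$$\lim_{L\to\infty}\ \limsup_k\ \Big|\frac1L\sum_{l=0}^{L-1}\langle U^{(j_k+l)h_k}f,f\rangle-a\|f\|_2^2\Big|=0 .$$
Thus (i) holds with $n_k=(j_k+l)h_k$ for some fixed $l$.

Otherwise we may assume that $g_{t_k}\Lambda_T$ converges to a lattice $\Lambda$, and that there are vectors $(1+\xi_k,\eta_k)\in\Lambda_T$ with $\xi_k=o(2^{-t_k})$ and $\eta_k=o(2^{t_k})$. Let $\theta(u)$ be the fractional part of $u/(1+\beta)$. Up to an additive constant, the indicator of $[0,1+\xi_k[\,\subset\T$ is
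$$\theta(u-1-\xi_k)-\theta(u)=\theta(R^{(1+\beta)\eta_k}u)-\theta(u)=\Theta_k(Ru)-\Theta_k(u),$$
where $\Theta_k$ is a Birkhoff sum of $\theta$, of variation $O(|\eta_k|)$. Take $\gamma\in\Lambda$ of height $w>0$, with approximants $(x_k,y_k)$. By summation, $\tau_k(u)$ is equal to a constant plus $\Theta_k(Ru-x_k)-\Theta_k(Ru)$, up to an error $O(y_k|\xi_k|)$ in $L^1$. So its $L^1$ distance to a constant is $O(|x_k\eta_k|+y_k|\xi_k|)=o(1)$. Hence $\tau_k$ is equal to a single integer $n_k\sim w2^{t_k}$ outside a set of measure $o(1)$, and \eqref{ret} gives (ii).
\end{proof}

\section{A rigidity lemma for pairs of lattices}

Let $\Pi=\diag(0,1)$. For two lattices $\Lambda,\Lambda'$ and integers $s,t$, we put
$$\rho_{\Lambda,\Lambda'}(s,t)=\inf\big\{\|g_s(\Pi-\psi)g_{-t}\|:\ \psi\text{ linear},\ \psi\Lambda'\subset\Lambda\big\}.$$
Suppose $\Lambda'$ has a basis with heights $w_1,w_2$, whose images by $g_t$ have norm at most $C$. Sending the $i$-th basis vector to a point of $\Lambda$ which realizes $d_\Lambda(s,w_i)$, we get
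\begin{equation}\label{rho}
\rho_{\Lambda,\Lambda'}(s,t)\le2C\max\big(d_\Lambda(s,w_1),d_\Lambda(s,w_2)\big).
\end{equation}

In the next lemma nothing is assumed at the times outside $G$, and these may contain arbitrarily long intervals.

\begin{lemma}\label{lat}
For every compact set $\mathcal L$ of lattices there is $\delta>0$ with the following property. Let $G\subset\N$ have lower density greater than $\frac{199}{200}$. Suppose that $g_t\Lambda$ and $g_t\Lambda'$ are in $\mathcal L$ for all $t\in G$, and that
$$\rho_{\Lambda,\Lambda'}(s,t)<\delta\quad\text{for all large }s,t\in G\text{ with }\tfrac1{10}\le\tfrac st\le\tfrac9{10}.$$
Then there is a linear map $\psi$ which fixes the vertical axis pointwise and satisfies $\psi\Lambda'\subset\Lambda$.
\end{lemma}

\begin{proof}
Choose $\delta$ such that every nonzero linear map sending a lattice of $\mathcal L$ into a lattice of $\mathcal L$ has norm at least $3\delta$. For $\psi$ with $\psi\Lambda'\subset\Lambda$, write $\Pi-\psi=(X_{ij})$ and
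$$\Phi_\psi(s,t)=\|g_s(\Pi-\psi)g_{-t}\|=\max\big(2^{s-t}|X_{11}|,\ 2^{s+t}|X_{12}|,\ 2^{-s-t}|X_{21}|,\ 2^{t-s}|X_{22}|\big).$$
By the choice of $\delta$,
\begin{equation}\label{sep}
\Phi_\psi(s,t)+\Phi_{\tilde\psi}(s,t)\ge3\delta\qquad\text{if }s,t\in G\text{ and }\psi\ne\tilde\psi .
\end{equation}

Let $N$ be large. Call an integer \emph{central} if, in every interval of at most $5N+1$ integers having it as an endpoint, more than half of the elements are in $G$. A central integer is in $G$. The non-central integers of $[10N,31N]$ are covered by subintervals of $[5N,36N]$, each having at least half of its elements outside $G$. Extracting a subcover of multiplicity at most two, we see that they number at most $4\,\#([0,36N]\setminus G)<N$. So we can choose central integers $s_N\in[10N,11N]$ and $t_N\in[30N,31N]$. By hypothesis there is $\psi_N$ such that $\phi=\Phi_{\psi_N}(s_N,t_N)<\delta$.

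We claim that $2^{5N}\phi<\delta$. Otherwise $\delta\le2^r\phi<2\delta$ for some $1\le r\le5N$. Consider a term which realizes the maximum $\phi$, and let $\epsilon_1,\epsilon_2$ be the signs of $s$ and $t$ in its exponent. At each of the points
$$(s,t)=\big(s_N+\epsilon_1i,\ t_N+\epsilon_2(r-i)\big),\qquad0\le i\le r,$$
that term is multiplied by $2^r$, and no term is multiplied by more. So $\Phi_{\psi_N}(s,t)\in[\delta,2\delta[$ at all these points. As $s_N$ and $t_N$ are central, one of the points is in $G\times G$. It satisfies $\frac5{36}\le\frac st\le\frac{16}{25}$, so there is $\psi$ with $\Phi_\psi(s,t)<\delta$. Then $\psi\neq\psi_N$, which contradicts \eqref{sep}.

Now $|s_{N+1}-s_N|+|t_{N+1}-t_N|\le5N$, so the claim gives $\Phi_{\psi_N}(s_{N+1},t_{N+1})<\delta$. By \eqref{sep}, $\psi_{N+1}=\psi_N$. Hence a single $\psi$ satisfies $\Phi_\psi(s_N,t_N)<\delta$ for all large $N$. This forces $X_{12}=X_{22}=0$, that is, $\psi(0,1)=(0,1)$.
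\end{proof}

\begin{lemma}\label{inv}
Suppose $\Lambda$ has no nonzero vertical vector. Let $\psi,\psi'$ be linear maps fixing the vertical axis pointwise, with $\psi\Lambda'\subset\Lambda$ and $\psi'\Lambda\subset\Lambda'$. Then $\psi$ is unique, $\psi\Lambda'=\Lambda$, and
$$\psi=\begin{pmatrix}\pm1&0\\ b&1\end{pmatrix}\quad\text{for some real }b.$$
\end{lemma}

\begin{proof}
The map $\psi\psi'-\mathrm{Id}$ sends $\Lambda$ into itself, so its kernel is spanned by vectors of $\Lambda$. This kernel contains the vertical axis, so it is the whole plane. Thus $\psi$ is the inverse of $\psi'$, which gives $\psi\Lambda'=\Lambda$ and $\det\psi=\pm1$.
\end{proof}

\section{Spectral disjointness}

We now prove the second half of Theorem \ref{main}. Let $T$ be tight, and suppose that $S$ and $T$ are not spectrally disjoint. Then there are unit vectors $f,f'\in L^2_0$ which have the same spectral measure $\kappa$, for $U_T$ and $U_S$ respectively. Both $U_T^nf$ and $U_S^nf'$ correspond to the function $z^n$ in $L^2(\kappa)$, so weak or strong convergence along a sequence passes from one to the other. We have to show that $\Gamma(S)=\Gamma(T)$.

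Let $\overline\X=\X\cup\{\infty\}$ be the one-point compactification, and $p_t=(g_tM_T,g_tM_S)$. Let $\mathcal M$ be the set of limit points of the probability measures $\frac1N\sum_{t=0}^{N-1}\delta_{p_t}$ on $\overline\X\times\overline\X$. Each $\nu\in\mathcal M$ is invariant under $g_1\times g_1$, and each point of its support is the limit of some $p_{t_k}$ with $t_k\to+\infty$. By Lemma \ref{tig}, $\nu(\X\times\overline\X)=1$.

An element of $\X$ which is recurrent in both directions is regular, since a vector on an axis is contracted to $0$ in one of the two directions. So, by Poincar\'e's recurrence theorem, $\nu$-almost surely each coordinate which lies in $\X$ is regular. In particular $T$ is weakly mixing by Lemma \ref{box}, and \emph{$\kappa$ is continuous}.

\begin{lemma}\label{st1}
The exchange $S$ is tight.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{tig}, some $\nu\in\mathcal M$ gives positive mass to $\X\times\{\infty\}$. We can then find $p_{t_k}\to(M,\infty)$, where $M=(\Lambda,\Lambda+v)$ is regular and $g_{-i_m}M\to M$ for some $i_m\to+\infty$. We apply Lemma \ref{deg} to $S$.

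In case (ii), $U_T^{n_k}f\to f$ with $n_k\sim w2^{t_k}$. Corollary \ref{qui}(b) gives $(0,w)\in\Lambda$, which contradicts regularity.

In case (i), Corollary \ref{qui}(a) gives $d_\Lambda(-i_m,w)\to0$ for every $w\in[1,2]$. But the lattices $g_{-i_m}\Lambda$ are $c$-separated for some $c>0$, and $g_{-i_m}(0,w)$ runs over a vertical segment of length $2^{i_m}$. So the set of $w\in[1,2]$ with $d_\Lambda(-i_m,w)<c/8$ has measure at most $\frac14+o(1)$. This contradicts dominated convergence.
\end{proof}

From now on $S$ and $T$ play symmetric roles. For each $\eps>0$ there is a compact set $\K_\eps\subset\X$, \emph{made of regular elements}, such that
$$\nu(\K_\eps\times\K_\eps)>1-\eps\qquad\text{for all }\nu\in\mathcal M.$$
Indeed, by tightness we can choose $c_j>0$, $j\ge0$, such that both marginals of every $\nu$ give mass at most $2^{-j-4}\eps$ to $\{\ell<c_j\}$. Take $i_0=0$ and integers $i_j$ with $2^{i_j}c_j\to\infty$. Then the set of $M$ such that $\ell(g_{\pm i_j}M)\ge c_j$ for all $j$ and both signs is suitable.

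\begin{lemma}\label{st2}
For every $\nu\in\mathcal M$ and $\nu$-almost every $(M,M')$, the underlying lattices satisfy $\Lambda=\diag(\pm1,1)\Lambda'$.
\end{lemma}

\begin{proof}
Fix $\eps$. Let $(M,M')=\lim p_{t_k}$ be a pair of regular elements in the support of $\nu$, and let $\gamma'\in\Lambda'$ have height $w>0$. Lemma \ref{fac} for $S$ gives, along a subsequence, integers $h'_k\sim w2^{t_k}$ such that $z^{h'_k}$ tends weakly in $L^2(\kappa)$ to a nonzero Laurent polynomial. As $\kappa$ is continuous, this limit is nonzero in $L^2(\kappa)$. By Corollary \ref{qui}(a) for $T$, $d_\Lambda(-i,w)\to0$ when $i\to+\infty$ with $g_{-i}M\in\K_\eps$. Applying this to a basis of $\Lambda'$ and using \eqref{rho}, we get $\rho_{\Lambda,\Lambda'}(-i,0)\to0$ along the same $i$.

Let $\delta$ be given by Lemma \ref{lat} for the lattices underlying $\K_\eps$. For $i_*$ large enough, the set $\mathcal G$ of pairs in $\K_\eps\times\K_\eps$ such that
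$$\rho_{\Lambda,\Lambda'}(-i,0)<\delta\quad\text{whenever }i\ge i_*\text{ and }g_{-i}M\in\K_\eps$$
has measure greater than $1-2\eps$. By Birkhoff's theorem and Markov's inequality, for $(M,M')$ outside a set of measure $400\eps$, the set $G=\{t\in\N:(g_tM,g_tM')\in\mathcal G\}$ has density greater than $\frac{199}{200}$. For $s,t\in G$ with $t-s\ge i_*$,
$$\rho_{\Lambda,\Lambda'}(s,t)=\rho_{g_t\Lambda,g_t\Lambda'}(s-t,0)<\delta .$$
So Lemma \ref{lat} applies. As $\eps$ is arbitrary, its conclusion holds for almost every pair, and also with $\Lambda$ and $\Lambda'$ exchanged.

Lemma \ref{inv} now defines almost everywhere a measurable function $b(M,M')$. It is divided by $4$ under $g_1\times g_1$. Since $\nu$ is an invariant probability measure, $b=0$ almost everywhere.
\end{proof}

At this stage we know only that the renormalized lattices of $S$ and $T$ are close, up to a reflection, at most times. A second use of Lemma \ref{lat} gives an exact relation.

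\begin{proof}[End of the proof of Theorem \ref{main}]
Let $\eps=\frac1{400}$, and let $\mathcal F$ be the compact set of pairs in $\K_\eps\times\K_\eps$ with $\Lambda=\diag(\pm1,1)\Lambda'$. By Lemma \ref{st2}, $\nu(\mathcal F)>1-\eps$ for all $\nu\in\mathcal M$. So the times at which $p_t$ visits any given neighbourhood of $\mathcal F$ have lower density at least $1-\eps$. Letting the neighbourhood shrink slowly, we get $G\subset\N$, of lower density at least $1-\eps$, such that all limit points of $(p_t)_{t\in G}$ are in $\mathcal F$. We claim that
\begin{equation}\label{fin}
\rho_{\Lambda_T,\Lambda_S}(s_k,t_k)\to0\quad\text{whenever }s_k,t_k\in G,\ \ t_k\to\infty,\ \ \tfrac1{10}\le\tfrac{s_k}{t_k}\le\tfrac9{10}.
\end{equation}

It is enough to prove this along a subsequence, so we assume that $p_{s_k}$ and $p_{t_k}$ converge. Let $\Lambda,\Lambda'$ be the lattices underlying $\lim p_{t_k}$. Let $\gamma'\in\Lambda'$ have positive height, and let $\gamma\in\Lambda$ have the same height. Denote their approximants by $(x'_k,y'_k)\in\Lambda_S$ and $(x_k,y_k)\in\Lambda_T$, and put
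$$h_k=\lfloor y_k\rfloor,\qquad h'_k=\lfloor y'_k\rfloor,\qquad r_k=h'_k-h_k=o(2^{t_k}).$$
Let $P$ and $P'$ be the Laurent polynomials given by Lemma \ref{fac} for $(T,\gamma)$ and $(S,\gamma')$. We may assume that $z^{r_k}$ tends weakly to some $q$ in $L^2(\kappa)$. That lemma gives the weak limits
$$z^{h_k}\to P,\quad z^{h'_k}\to Pq\quad(\text{from }T),\qquad\qquad z^{h'_k}\to P',\quad z^{h_k}\to P'\bar q\quad(\text{from }S).$$
Therefore $P=P|q|^2$ in $L^2(\kappa)$. As $P$ has finitely many zeros and $\kappa$ is continuous, $|q|=1$ almost everywhere. So $z^{r_k}$ converges in norm, and so does $U_T^{r_k}f$.

By Lemma \ref{tig}, $D(|r_k|)=O(2^{t_k/20})=o(2^{s_k})$. We can thus apply Corollary \ref{qui}(b) to $T$ at the times $s_k$, and get $d_{\Lambda_T}(s_k,r_k)\to0$. Also $d_{\Lambda_T}(s_k,y_k)\le2^{s_k}|x_k|=O(2^{s_k-t_k})$, which tends to $0$. Since $y'_k=y_k+r_k+O(1)$, subadditivity gives $d_{\Lambda_T}(s_k,y'_k)\to0$. We apply this to the two vectors of a basis of $\Lambda'$. Their approximants form a basis of $\Lambda_S$ for large $k$, so \eqref{rho} proves \eqref{fin}.

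By Lemma \ref{lat}, a linear map fixing the vertical axis pointwise sends $\Lambda_S$ into $\Lambda_T$. By symmetry, another one sends $\Lambda_T$ into $\Lambda_S$. By Lemma \ref{inv}, the two lattices have the same abscissae, that is, $\Gamma(S)=\Gamma(T)$.
\end{proof}

Some hypothesis on $T$ is needed in Theorem \ref{main}. There are i.d.o.c.\ exchanges $T$ with an eigenvalue $e^{2i\pi\theta}$, $\theta$ irrational \cite{fhz3}. As the $\mathrm{SL}_2(\Z)$-orbit of $(1,\theta)$ is dense in the plane, there is an exchange $S$ with $\Gamma(S)=\Z+\theta\Z$. The argument of Section 2, which is still valid for $\beta=0$, conjugates $S$ to the rotation of angle $\theta$. So $S$ and $T$ share an eigenvalue, although $1$ is in $\Gamma(S)$ and not in $\Gamma(T)$.

We do not know \emph{whether tightness can be replaced by Boshernitzan's criterion $\B'<\infty$}. If so, $\B'$ would, like $\B$, be a spectral invariant on the whole i.d.o.c.\ family. Our method also says nothing on exchanges of higher genus, because the identity \eqref{com}, on which Proposition \ref{key} rests, expresses the commutation of the translations of a torus.

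\begin{thebibliography}{99}

\bibitem{ber} P. Berk, \emph{On disjointness of 3-IETs from mixing and lightly mixing systems}, arXiv:2610.16657.

\bibitem{bcf} V. Berth\'e, N. Chekhova, S. Ferenczi, \emph{Covering numbers: arithmetics and dynamics for rotations and interval exchanges}, J. Anal. Math. 79 (1999), 1--31.

\bibitem{bos} M. Boshernitzan, \emph{A condition for minimal interval exchange maps to be uniquely ergodic}, Duke Math. J. 52 (1985), 723--752.

\bibitem{cha} J. Chaika, \emph{Every ergodic transformation is disjoint from almost every interval exchange transformation}, Ann. of Math. 175 (2012), 237--253.

\bibitem{ce1} J. Chaika, A. Eskin, \emph{M\"obius disjointness for interval exchange transformations on three intervals}, J. Mod. Dyn. 14 (2019), 55--86.

\bibitem{ce2} J. Chaika, A. Eskin, \emph{Self-joinings for 3-IETs}, J. Eur. Math. Soc. 23 (2021), 2707--2731.

\bibitem{dj} A. del Junco, \emph{A family of counterexamples in ergodic theory}, Israel J. Math. 44 (1983), 160--188.

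\bibitem{fer} S. Ferenczi, \emph{Dynamical generalizations of the Lagrange spectrum}, WORDS 2011, arXiv:1108.3628.

\bibitem{fhz3} S. Ferenczi, C. Holton, L. Q. Zamboni, \emph{Structure of three-interval exchange transformations III: ergodic and spectral properties}, J. Anal. Math. 93 (2004), 103--138.

\bibitem{fhz4} S. Ferenczi, C. Holton, L. Q. Zamboni, \emph{Joinings of three-interval exchange transformations}, Ergodic Theory Dynam. Systems 25 (2005), 483--502.

\bibitem{gmp} J.-P. Gazeau, Z. Mas\'akov\'a, E. Pelantov\'a, \emph{Nested quasicrystalline discretisations of the line}, arXiv:math-ph/0601026.

\bibitem{hp} F. Hahn, W. Parry, \emph{Some characteristic properties of dynamical systems with quasi-discrete spectra}, Math. Systems Theory 2 (1968), 179--190.

\bibitem{hvn} P. R. Halmos, J. von Neumann, \emph{Operator methods in classical mechanics II}, Ann. of Math. 43 (1942), 332--350.

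\bibitem{hmu} P. Hubert, L. Marchese, C. Ulcigrai, \emph{Lagrange spectra in Teichm\"uller dynamics via renormalization}, Geom. Funct. Anal. 25 (2015), 180--255.

\bibitem{ks} A. B. Katok, A. M. Stepin, \emph{Approximations in ergodic theory}, Russian Math. Surveys 22 (1967), no. 5, 77--102.

\bibitem{kn} L. Kuipers, H. Niederreiter, \emph{Uniform distribution of sequences}, Wiley, 1974.

\bibitem{rat} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983), 277--313.

\end{thebibliography}

\end{document}
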